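\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[utf8]{inputenc}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Prj}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ol}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\eps}{\varepsilon}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
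\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\newtheorem*{conv}{Conventions}
\theoremstyle{remark}
\newtheorem{esempio}[teo]{Example}

\title{Non-uniruled varieties of zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the groups of birational automorphisms of zero entropy of non-uniruled complex projective varieties of any dimension. Up to finite index, such a group acts by unipotent affine maps on the fibers of a rational fibration in abelian varieties. The whole group $\Bir(X)$ has zero entropy if and only if it contains the Mordell--Weil group of such a fibration with finite index. Along the way we show that a group of any entropy acting on a minimal Calabi--Yau variety of irregularity zero has an invariant rational function if and only if it fixes a non-zero rational class in the closed movable cone. In dimension $\ge 4$ we use the recent theorem on the existence of good minimal models. Finally, we extend the description to all groups of zero entropy preserving a finite algebraic volume.
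\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a complex projective variety and $\Bir(X)$ its group of birational automorphisms. The \textit{entropy} of $g\in\Bir(X)$ is the exponential growth rate of the degrees of its iterates. We say that a group $G<\Bir(X)$ has \textit{zero entropy} if all its elements do, and that $X$ has zero entropy if $\Bir(X)$ does. Maps of zero entropy are expected to be integrable in a suitable sense \cite{BV}. We prove a precise form of this expectation when $X$ is not uniruled.\newline

For surfaces the picture is due to Gizatullin \cite{Giz}, Cantat \cite{Can} and Diller--Favre \cite{DF}: a map of zero entropy with unbounded degrees preserves a pencil of rational or elliptic curves. For K3 surfaces there is a corresponding statement about the whole group:

\begin{teo}[\cite{Og1}]\label{teo:oguiso}
A projective K3 surface with infinite automorphism group has zero entropy if and only if all its automorphisms preserve one elliptic pencil.
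\end{teo}

This criterion reduces the classification of K3 surfaces of zero entropy to lattice theory. Mezzedimi \cite{Mez} used it to find the $32$ N\'eron--Severi lattices that occur in the presence of an elliptic fibration with only irreducible fibers. The list was completed by Yu \cite{Yu} and by Brandhorst--Mezzedimi \cite{BM}, and Enriques surfaces were treated in \cite{MMV}.

In higher dimension the criterion itself was missing. There are bounds on the derived length of automorphism groups of zero entropy \cite{DLOZ}, but they do not produce a fibration. On hyperk\"ahler manifolds the Beauville--Bogomolov form links the problem to Lagrangian fibrations (see \cite{Og1}, \cite{AV}, \cite{DOORV}). On a general Calabi--Yau variety a map of zero entropy only provides an invariant numerical class, and the difficulty is to find divisors in it. For biregular maps this class is nef, so that the recent generalised abundance theorem \cite{OAI3} applies. For birational maps the class merely lies in the closure of the movable cone. It is not known a priori to be nef on any model, and semiampleness on some model is taken as a hypothesis in \cite{Og2}.\newline

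By an \textit{abelian fibration} we mean a dominant rational map $\pi:X\dashrightarrow Y$ whose generic fiber is birational to a torsor under an abelian variety $A$ over $\C(Y)$. We allow $\dim A=0$ and $\dim Y=0$. The \textit{Mordell--Weil group} $\MW(\pi)=A(\C(Y))$ acts on $X$ by translations. We extend Theorem \ref{teo:oguiso} as follows:

\begin{teo}\label{teo:main}
A non-uniruled projective variety $X$ has zero entropy if and only if it admits an abelian fibration $\pi$ such that $\MW(\pi)$ has finite index in $\Bir(X)$.
\end{teo}

In particular, either $\Bir(X)$ is virtually abelian or it contains an element of positive entropy. Theorem \ref{teo:main} follows from a description of all the subgroups of zero entropy. We call $G<\Bir(X)$ \textit{integrable} if a subgroup of finite index preserves every fiber of some abelian fibration, and acts on the generic fiber by affine maps with unipotent linear part.

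\begin{teo}\label{teo:groups}
Let $X$ be a non-uniruled projective variety. A group $G<\Bir(X)$ has zero entropy if and only if it is integrable.
\end{teo}

The fibration is the one given by the \textit{first integrals} of $G$, i.e. by its non-constant invariant rational functions. Our method for producing first integrals does not depend on the entropy, and it also gives:

\begin{teo}\label{teo:integrals}
Let $X$ be a $\Q$-factorial terminal projective variety with $K_X\sim_\Q0$ and $q(X)=0$. A group $G<\Bir(X)$ has a first integral if and only if it fixes a non-zero rational class in the closure of the movable cone.
\end{teo}

The proofs use the existence of good minimal models for klt pairs (Theorem \ref{teo:gmm}). This is classical in dimension $\le3$. In higher dimension it is the content of the 2026 preprints \cite{OAI1}, \cite{OAI2}, and our theorems depend on them. All the other results that we use are published, and we do not use \cite{OAI3}.

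The argument has three steps. In the first we restrict $G$ to a fiber of its first integrals, contract the periodic divisors, and apply the Beauville--Bogomolov decomposition. Hodge theory shows that $G$ preserves no fibration on a non-abelian factor $X$. It remains to prove that $G$ cannot fix a non-zero pseudo-effective divisor class $D$ on such a factor.

The second step is a lower bound for Seshadri constants. Curves of small degree through a very general point generate a fibration, as in \cite{CP}, \cite{EKL}, \cite{HK}. We show that this fibration becomes invariant once the linear system is multiplied by boundedly many of its translates. So a shortage of invariant fibrations forces Seshadri constants to be large. We apply this to $X$, and then to the $\Gm$-torsor over $X\times X$ attached to $\Ol(D)\boxtimes\Ol(-D)$, to which the action of $G\times G$ lifts.

The third step is an upper bound for Seshadri constants on the same torsor, obtained by reduction modulo $p$. The two bounds are incompatible for polarizations close to $D$. The device of playing jets on such a torsor against the Frobenius neighbourhood of the diagonal is not ours: to our knowledge it comes from the proof of non-vanishing in \cite{OAI1}. We give a full proof of the version that we need, which holds for big divisors.\newline

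One may ask what survives on uniruled varieties. Call \textit{algebraic volume} a measure $|\omega|^{2/m}$, with $\omega$ a non-zero rational $m$-canonical form. What matters is the finiteness of such a measure:

\begin{teo}\label{teo:volume}
Let $X$ be any projective variety. A group $G<\Bir(X)$ is integrable if and only if it has zero entropy and a subgroup of finite index preserves an algebraic volume of finite total mass.
\end{teo}

Section 1 collects what we need on fibrations and Calabi--Yau varieties, and Section 2 does the same for entropy. Sections 3 and 4 contain the lower and the upper bound for Seshadri constants. In Section 5 we combine them on irreducible Calabi--Yau varieties. In Section 6 we prove Theorems \ref{teo:main}, \ref{teo:groups} and \ref{teo:integrals}, and in Section 7 we prove Theorem \ref{teo:volume}.

\begin{conv}
Varieties are irreducible and defined over $\C$, apart from the reduction modulo $p$ in Section 4. The algebraic closure of a complex function field is isomorphic to $\C$, so we may regard geometric generic fibers as complex varieties. We write $q(X)$ for the irregularity of a resolution of $X$. Groups need not be finitely generated.
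\end{conv}

\section{Setup}

\subsection{Fibrations and first integrals}

A \textit{fibration} on $X$ is a dominant rational map $X\dashrightarrow Y$ with geometrically irreducible generic fiber. Up to birational equivalence, it is a subfield $\C(Y)$ that is algebraically closed in $\C(X)$. It is \textit{invariant} under $G<\Bir(X)$ if $G$ maps this subfield to itself. The group $G$ is \textit{primitive} if every invariant fibration has $\dim Y\in\{0,\dim X\}$.

Let $K_G$ be the algebraic closure in $\C(X)$ of the fixed field $\C(X)^G$, and $\pi_G$ the corresponding fibration.

\begin{lemma}\label{lemma:first}
\begin{enumerate}
\item $K_G$ does not change if $G$ is replaced by a subgroup of finite index. If $G'$ is a group of lifts of $G$ to a generically finite cover $X'$, surjecting onto $G$, then $K_{G'}$ is the algebraic closure of $K_G$ in $\C(X')$.
\item The subgroup $G_0<G$ acting trivially on $K_G$ has finite index, and it acts without first integrals on the geometric generic fiber of $\pi_G$.
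\end{enumerate}
\end{lemma}
\begin{proof}
A function with finite $G$-orbit is algebraic over $\C(X)^G$. The minimal polynomial over $\C(X)$ of a $G'$-invariant function has $G$-invariant coefficients. This gives (1). For (2), note that $K_G$ is finite over $\C(X)^G$. The function field of the geometric generic fiber is $\C(X)\otimes_{K_G}\overline{K_G}$, and its $G_0$-invariants are $\C(X)^{G_0}\otimes_{K_G}\overline{K_G}=\overline{K_G}$.
\end{proof}

A fibration $\pi:X\dashrightarrow Y$ is abelian as soon as its geometric generic fiber is birational to an abelian variety. Indeed, a smooth projective model of the generic fiber then maps birationally to its Albanese torsor $T$. Birational automorphisms of $T$ are biregular, so $\Bir(X/Y)=\Aut(T)$. Each of them has a \textit{linear part} in $\End(A)^\times$, and $\MW(\pi)$ consists of those with trivial linear part.

\subsection{Calabi--Yau varieties}

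Our reference for the minimal model program is \cite{KM}.

\begin{teo}[\cite{OAI1}, \cite{OAI2}; \cite{KM}, \cite{KMM} in dimension $\le3$]\label{teo:gmm}
Let $(X,\Delta)$ be a $\Q$-factorial projective klt pair, with $\Delta$ rational and $K_X+\Delta$ pseudo-effective. Then there is a $(K_X+\Delta)$-negative birational contraction to a $\Q$-factorial projective klt pair $(X',\Delta')$ with $K_{X'}+\Delta'$ semiample.
\end{teo}

\begin{cor}\label{cor:torsion}
In this situation, suppose that $G<\Bir(X)$ has no first integrals and preserves the spaces of pluricanonical forms $H^0(X,m(K_X+\Delta))$. Then $K_{X'}+\Delta'\sim_\Q0$.
\end{cor}
\begin{proof}
For divisible $m$ these forms generate $\Ol(m(K_{X'}+\Delta'))$, so $G$ acts on $(X',\Delta')$ by crepant birational maps. By \cite[Theorem 1.1]{FG}, the crepant birational maps of a projective log canonical pair with semiample log canonical divisor act on $H^0(m(K_{X'}+\Delta'))$ through a finite group. By Lemma \ref{lemma:first}(1) the ratio of any two of these forms is therefore constant.
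\end{proof}

\begin{defn}
A \textit{Calabi--Yau variety} is a $\Q$-factorial projective variety $X$ with canonical singularities and $K_X\sim_\Q0$. We call it \textit{irreducible} if $\dim X\ge2$, $K_X\sim0$, and on every quasi-\'etale cover of $X$ every non-zero reflexive form of positive degree has trivial kernel in the tangent space at a general point.
\end{defn}

Here a cover is quasi-\'etale if it is finite and \'etale in codimension $1$. Calabi--Yau varieties are not uniruled. Forms of degree $1$ and $\dim X-1$ always have a kernel, so an irreducible Calabi--Yau variety has no reflexive $1$-forms and no vector fields. In particular $q(X)=0$.

A \textit{pseudo-automorphism} is a birational automorphism that is an isomorphism in codimension $1$. Pseudo-automorphisms permute the prime divisors. On a Calabi--Yau variety they act on $\Cl(X)$ and on $N^1(X)$, preserving the pseudo-effective cone. A prime divisor with finite orbit is called \textit{periodic}.

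\begin{cor}\label{cor:model}
Let $X$ be non-uniruled, and let $G<\Bir(X)$ have no first integrals. Then $X$ is birational to a Calabi--Yau variety on which $G$ acts by pseudo-automorphisms.
\end{cor}
\begin{proof}
A smooth model has pseudo-effective canonical divisor by \cite{BDPP}. Apply Corollary \ref{cor:torsion} to it, with $\Delta=0$. The model $X'$ is terminal and minimal, so its birational automorphisms are pseudo-automorphisms \cite[Corollary 3.54]{KM}.
\end{proof}

\begin{teo}[\cite{HP}, Theorem 1.5]\label{teo:bb}
Every Calabi--Yau variety has a quasi-\'etale cover $A\times X_1\times\dots\times X_r$, where $A$ is an abelian variety and the small $\Q$-factorializations of the $X_i$ are irreducible Calabi--Yau varieties.
\end{teo}

Indeed, on the quasi-\'etale covers of the factors given by \cite{HP}, the algebra of reflexive forms is generated by a volume form or by a symplectic form. Small $\Q$-factorializations exist by \cite{BCHM}.

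\begin{lemma}\label{lemma:big}
Let $X$ be a Calabi--Yau variety with $q(X)=0$, and $G$ a group of pseudo-automorphisms fixing a class in $N^1(X)_\Q$. Then a positive multiple of this class is represented by a Cartier divisor $D$ with $g^*D\sim D$ for all $g\in G$. If the class is big, then $G$ is finite.
\end{lemma}
\begin{proof}
Since $q(X)=0$, the group $\Cl(X)$ is finitely generated and the kernel of $\Cl(X)\to N^1(X)_\Q$ is finite. This gives the first claim. If $D$ is big, $G$ acts faithfully by projective transformations on the image of $|mD|$ for $m\gg0$. Its Zariski closure is a linear algebraic group acting faithfully on a non-uniruled variety, hence it is finite.
\end{proof}

\section{Entropy on projective varieties}

In this section we recall the formal properties of entropy, and we work out what its vanishing means on Calabi--Yau and on abelian varieties.

\begin{defn}
Let $H$ be an ample divisor on a normal projective variety $X$ of dimension $d$, and $g\in\Bir(X)$. The \textit{entropy} of $g$ is $h(g)=\lim_{n}\frac1n\log\big((g^n)^*H\cdot H^{d-1}\big)$. We set $h(g)=0$ if $d=0$.
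\end{defn}

This is the logarithm of the first dynamical degree. For an automorphism of a smooth variety it vanishes if and only if the topological entropy does. It is a birational invariant, and $h(g^n)=nh(g)$ for $n\ge1$. We use the following standard facts (see \cite{DN}, \cite{Dang}).
\begin{itemize}
\item The entropy is unchanged by lifting to a generically finite cover, and it does not increase on the base of an invariant fibration.
\item If $g$ acts trivially on the base of a fibration, then $h(g)$ is the entropy of $g$ on the geometric generic fiber.
\item For a pseudo-automorphism of a $\Q$-factorial variety, $e^{h(g)}$ is the spectral radius of $g^*$ on $N^1(X)$. For an automorphism of an abelian variety, it is the square of the spectral radius on $H_1$.
\end{itemize}

Suppose that all elements of a subgroup of $\mathrm{GL}_r(\Z)$ have spectral radius $1$. Their eigenvalues are roots of unity by Kronecker's theorem, so those congruent to the identity modulo $3$ are unipotent. By Kolchin's theorem this subgroup of finite index is unitriangular in a rational basis.

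\begin{lemma}\label{lemma:class}
Let $G$ be a group of pseudo-automorphisms of zero entropy of a Calabi--Yau variety of positive dimension. Then a subgroup of finite index fixes a non-zero rational pseudo-effective class.
\end{lemma}
\begin{proof}
We may assume that $N^1(X)_\Q$ has a flag of subspaces $N_i$ with $(g^*-1)N_i\subseteq N_{i-1}$ for all $g\in G$. Take $i$ minimal such that $N_i$ contains a non-zero pseudo-effective class $v$. If $g^*v\ne v$, then $(g^*)^nv$ is a non-constant polynomial in $n$. Its leading coefficient is pseudo-effective and lies in $N_{i-1}$, a contradiction.
\end{proof}

\begin{lemma}\label{lemma:translations}
Let $G$ be a group of automorphisms of the variety underlying an abelian variety $A$. Assume that $G$ has zero entropy and no first integrals. Then every finite group of automorphisms of $A$ normalized by $G$ consists of translations.
\end{lemma}
\begin{proof}
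Let $f$ be an element of the finite group, with linear part $\ell$. Passing to finite index, we may assume that $G$ commutes with $f$ and has unipotent linear parts. Both $f$ and $G$ act on $A'=A/\ker(\ell-1)^0$. As $\ell$ has finite order, $\ell-1$ is an isogeny of $A'$. So the fixed locus of $f$ on $A'$ is finite and non-empty, and we may assume that $G$ fixes one of its points. With this point as origin, $G$ acts on $A'$ by unipotent homomorphisms. If $A'\neq0$, Kolchin's theorem shows that $A'/\sum_g(g-1)A'$ is a non-zero quotient on which $G$ acts trivially. This is impossible, so $A'=0$ and $\ell=1$.
\end{proof}

\begin{lemma}\label{lemma:integrable}
Integrable groups have zero entropy. Conversely, if $G$ has zero entropy and $\pi_G$ is an abelian fibration, then $G$ is integrable.
\end{lemma}
\begin{proof}
If $X\dashrightarrow Y$ is abelian, an element of $\Bir(X/Y)$ has zero entropy if and only if its linear part has spectral radius $1$ on $H_1$. This gives the first claim. For the second, take the elements of $G_0$ whose linear part is congruent to the identity modulo $3$.
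\end{proof}

\section{Seshadri constants and invariant fibrations}

This section contains the lower bound. Here $Z$ is any normal quasi-projective variety, of dimension $n\ge1$.\newline

A \textit{linear system} is a non-zero finite-dimensional subspace $V\subseteq\C(Z)$, and $VW$ is the span of the products of elements of $V$ and $W$. We view $H^0(Z,N)$ as a subspace of $\C(Z)$. If $V$ separates $s$-jets and $W$ separates $s'$-jets at a smooth point, then $VW$ separates $(s+s')$-jets there.

\begin{defn}
The \textit{Seshadri constant} of a $\Q$-divisor $N$ on $Z$ is
$$\eps(N)=\sup\{s/t\mid H^0(Z,tN)\text{ separates $s$-jets at a general point}\}.$$
If $Z$ is projective and $N$ is big, the \textit{width} $w(N)$ is the supremum of the numbers $\mathrm{ord}_z(f)/t$, where $z$ is a very general point and $0\ne f\in H^0(Z,tN)$.
\end{defn}

Both invariants are homogeneous, and they do not decrease if we add a divisor that is $\Q$-linearly equivalent to an effective one. For a big divisor on a projective variety, counting jets gives
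\begin{equation}\label{eq:vol}
\eps(N)^n\le\vol(N)\le w(N)^n.
\end{equation}

Fix a countable algebraically closed field $k\subset\C$ over which $Z$ and the linear systems and birational maps under consideration are defined. A point of $Z$ is \textit{generic} if it lies in no proper closed subset defined over $k$. The group $\Aut(\C/k)$ permutes the generic points transitively.

For an irreducible curve $C$ through a generic point, let $\deg_V(C)$ be the degree of the pull-back of $\Ol(1)$ under the map defined by $V$ on the smooth projective model of $C$. Then $\deg_{VW}=\deg_V+\deg_W$, and $\deg_{g^*V}(C)=\deg_V(gC)$ for a birational map $g$. Given $\alpha>0$ and a generic point $z$, we put
$$\Cc_V(z)=\{C\ni z\mid \deg_V(C)\le\alpha\mult_z(C)\},\qquad K_V=\{\varphi\in k(Z)\mid\varphi\text{ is constant on every }C\in\Cc_V(z)\}.$$
The field $K_V$ is independent of $z$ and algebraically closed in $k(Z)$, so it defines a fibration. It equals $k(Z)$ if and only if $\Cc_V(z)$ is empty. The next statement is a variant of the differentiation argument of \cite{EKL} and \cite{HK}.

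\begin{prop}\label{prop:fiber}
Let $F$ be the fiber through $z$ of the fibration defined by $K_V$, and $e=\dim F$. Then every non-zero element of $V|_F$ vanishes at $z$ to order at most $e\alpha$.
\end{prop}
\begin{proof}
We shrink $Z$ so that $V$ consists of regular functions without common zeros. For an irreducible closed subset $B$, let $k_B$ be its smallest field of definition containing $k$. A point is \textit{generic on $B$} if it lies in no proper closed subset of $B$ defined over $k_B$. Call $B$ \textit{saturated} if one (equivalently, every) point $y$ generic on $B$ is generic in $Z$, and all curves of $\Cc_V(y)$ lie in $B$. The fiber $F$ is saturated, and $z$ is generic on it.

We first show that $F$ has minimal dimension among saturated subsets. Let $F'$ be saturated of minimal dimension. After conjugating, we may assume that $z$ is generic on $F'$. Let $\sigma\in\Aut(\C/k(z))$, and let $B$ be a component of $F'\cap\sigma F'$ through $z$. A very general point $y\in B$ is generic on $F'$ and on $\sigma F'$, because $z$ is. So the curves of $\Cc_V(y)$ lie in $F'\cap\sigma F'$. As $y$ is on no other component, they lie in $B$. Hence $B$ is saturated, and $\sigma F'=F'$ by minimality.

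Therefore $k_{F'}\subseteq k(z)$, that is, $k_{F'}=\{\varphi(z)\mid\varphi\in K'\}$ for a subfield $K'\subseteq k(Z)$. For $\varphi\in K'$ the function $\varphi-\varphi(z)$ is defined over $k_{F'}$ and vanishes at $z$, so it vanishes on $F'$. Since $F'$ is saturated, we get $K'\subseteq K_V$. Now $F'$ and $F$ are the loci of $z$ over the values at $z$ of $K'$ and of $K_V$. So $F\subseteq F'$, and $F=F'$ by minimality.

For $y$ generic on $F$, let $I_m(y)\subseteq V|_F$ be the space of functions vanishing to order $\ge m$ at $y$. We claim that, for $m,b\ge1$,
\begin{equation}\label{eq:diff}
I_m(z)\subseteq I_b(y)\quad\Longrightarrow\quad I_{m+1}(z)\subseteq I_{b+1}(y).
\end{equation}
Let $x_1,\dots,x_e$ be a transcendence basis of $k_F(F)$ over $k_F$, with partial derivatives $\partial_i$. The $x_i$ are local coordinates on $F$ at $y$ and at $z$. A derivation $\xi$ of $\C$ over $k_F$ acts coefficientwise on $V|_F$, which is defined over $k_F$. The chain rule gives
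$$\xi\big((\partial^\gamma f)(y)\big)=(\partial^\gamma\xi f)(y)+\sum_i\xi(x_i(y))\,(\partial_i\partial^\gamma f)(y).$$
Applied at $z$, it shows that $\xi I_{m+1}(z)\subseteq I_m(z)$. So if $f\in I_{m+1}(z)$, both $f$ and $\xi f$ lie in $I_b(y)$, and the last sum vanishes for $|\gamma|=b-1$. The $x_i(y)$ are algebraically independent over $k_F$, so the values $\xi(x_i(y))$ can be prescribed freely. Hence $f\in I_{b+1}(y)$, proving (\ref{eq:diff}).

Put $a=\lfloor\alpha\rfloor$ and $B_0=\{z\}$. Suppose that $B_i\subsetneq F$ is irreducible and closed, contains $z$, and that $I_{1+ia}(z)$ vanishes on it. A very general $y\in B_i$ is generic on $F$. Since $B_i$ is not saturated, some $C\in\Cc_V(y)$ is not contained in $B_i$, while $C\subseteq F$. By (\ref{eq:diff}) we have $I_{1+(i+1)a}(z)\subseteq I_{1+a}(y)$. These functions vanish on $C$, because $(1+a)\mult_y(C)>\deg_V(C)$. As $y$ is very general, $B_i$ is not a component of their common zero locus. So this locus contains an irreducible $B_{i+1}\supsetneq B_i$. We reach $F$ in at most $e$ steps, and thus $I_{1+ea}(z)=0$.
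\end{proof}

\begin{teo}\label{teo:lower}
Let $\Gamma<\Bir(Z)$ be generated by a finite symmetric set $S\ni1$. Let $V$ be a linear system and $T>0$. Assume that, for every $\Gamma$-invariant fibration with fibers of positive dimension, the restriction of $V$ to the fiber through a very general point $z$ contains a non-zero function vanishing at $z$ to order $>T$. If $N$ is a divisor with
$$\prod_{g\in S^n}g^*V\subseteq H^0(Z,N),$$
then $\eps(N)\ge T/n$.
\end{teo}
\begin{proof}
Put $\alpha=T/n$ and $V_j=\prod_{g\in S^j}g^*V$, where $S^j\subseteq\Gamma$ is the set of products of $j$ elements of $S$. For $g\in S$ we have $S^jg\subseteq S^{j+1}$, so $\deg_{V_j}(gC)\le\deg_{V_{j+1}}(C)$. Thus $g$ maps $\Cc_{V_{j+1}}(z)$ into $\Cc_{V_j}(gz)$, and
$$g^*K_{V_j}\subseteq K_{V_{j+1}}\qquad\text{for all }g\in S.$$
In particular $K_{V_0}\subseteq\dots\subseteq K_{V_n}$. Suppose that $K_{V_n}\ne k(Z)$. These $n+1$ fields are algebraically closed in $k(Z)$ and have transcendence degree $<n$, so $K_{V_j}=K_{V_{j+1}}$ for some $j$. This field defines a $\Gamma$-invariant fibration, whose fiber $F$ through $z$ has positive dimension. We have $\varphi V\subseteq V_j$ for some $0\ne\varphi\in k(Z)$, and $\varphi$ is a unit at $z$. So Proposition \ref{prop:fiber} bounds the orders at $z$ of the non-zero elements of $V|_F$ by $n\alpha=T$, against the hypothesis.

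Hence $\Cc_{V_n}(z)$ is empty. Let $Z'$ be a smooth projective model over $k$ on which $V_n$ generates a line bundle $\Ol(M)$. On the blow-up of $Z'$ at $z$, with exceptional divisor $E$, the class $M-\alpha E$ is nef. In particular $M$ is big, and $tM-(s+n)E$ is nef and big when $s+n<t\alpha$. By Kawamata--Viehweg vanishing, $K_{Z'}+tM$ then separates $s$-jets at $z$. For some $t_0$ the system $|t_0M-K_{Z'}|$ has a member defined over $k$, which avoids $z$. Therefore $\eps(M)\ge\alpha$.

Finally, every $f\in H^0(Z',tM)$ satisfies $v(f)\ge t\min v(V_n)$ for each divisorial valuation $v$. So $H^0(Z',tM)\subseteq H^0(Z,tN)$, and $\eps(N)\ge\alpha$.
\end{proof}

\section{Seshadri constants on a torsor over $X\times X$}

Let $X$ be a Calabi--Yau variety of dimension $d\ge2$ and $D$ a Cartier divisor on $X$. Consider the $\Gm$-torsor
$$Z=\mathrm{Spec}_{X\times X}\bigoplus_{j\in\Z}\big(\Ol(jD)\boxtimes\Ol(-jD)\big)u^j.$$
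It has dimension $n=2d+1$ and function field $\C(X\times X)(u)$. For a divisor $B$ on $X$, let $B_Z$ be the pull-back of $B\times X+X\times B$. Then
\begin{equation}\label{eq:weights}
H^0(Z,B_Z)=\bigoplus_{j\in\Z}H^0(X,B+jD)\otimes H^0(X,B-jD)\,u^j,
\end{equation}
and we call $j$ the \textit{weight}. There may be very many weights, but the following bound does not depend on $D$.

\begin{teo}\label{teo:upper}
For every big $\Q$-divisor $B$ on $X$ we have $\eps(B_Z)\le 8n\,w(B)$.
\end{teo}
\begin{proof}
Suppose not. After replacing $B$ by a multiple, $B$ is Cartier, and a finite-dimensional space $R\subseteq H^0(Z,B_Z)$ spanned by homogeneous elements separates $s$-jets at a general point, with
\begin{equation}\label{eq:s}
s>8n\,w(B).
\end{equation}

\textit{Step 1: a flag.} Up to $\Q$-linear equivalence, a small multiple of $B$ is the log canonical divisor of a klt pair on $X$. By \cite{BCHM} it has an ample model. This is a birational contraction $X\dashrightarrow X_0$ such that the push-forward $B_0$ of $B$ is ample and $B_0^d=\vol(B)$. Let $Y$ be a common resolution of $X$ and $X_0$. We keep the letters $B,D$ for the pull-backs from $X$, and we write $M$ for the pull-back of $B_0$. Then $B-M$ is exceptional over $X_0$.

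Take general members of $|\ell_1M|,\dots,|\ell_{d-1}M|$, with the $\ell_i$ large and divisible. Their successive intersections form a flag $Y=Y_0\supset\dots\supset Y_{d-1}=C$ of smooth irreducible subvarieties. The curve $C$ avoids the exceptional locus of $Y\to X_0$, and $K_{X_0}\sim_\Q0$. Hence
$$K_Y\cdot C=0,\qquad \mu:=B\cdot C=M\cdot C=\ell_1\cdots\ell_{d-1}\vol(B).$$
We may assume $\mu\ge s$. Miyaoka's theorem \cite{Miy} states that the cotangent sheaf of a non-uniruled normal projective variety is nef on a general complete intersection curve of high degree. So $\Omega_Y|_C$ is nef. It has degree $0$, hence $T_Y|_C$ is nef as well. Thus $T_Y|_C(P)$ is ample for a point $P\in C$.

\textit{Step 2: a movable class.} Let $\widehat Y$ be the blow-up of $Y$ at a very general point $y_0$, with exceptional divisor $E$. Put $\Lambda=\frac{3n}{s}B+\frac12K_Y$. Since $K_Y$ is $\Q$-linearly equivalent to an effective divisor exceptional over $X$, the class $\Lambda$ is big, and $w(\Lambda)=\frac{3n}sw(B)<\frac38$ by (\ref{eq:s}). So $\Lambda-\frac12E$ is not pseudo-effective, as otherwise $\Lambda-\frac38E$ would be big. By \cite[Theorem 2.2]{BDPP} there is a class $\gamma$, the push-forward of an intersection of $d-1$ ample divisors on a modification of $\widehat Y$, with
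\begin{equation}\label{eq:gamma}
\Big(\frac{3n}{s}B+\frac12K_Y-\frac12E\Big)\cdot\gamma<0.
\end{equation}
Effective divisors are non-negative on $\gamma$. So $B\cdot\gamma\ge0$ and $K_Y\cdot\gamma\ge0$. By (\ref{eq:weights}) we also have
\begin{equation}\label{eq:j}
|j\,D\cdot\gamma|\le B\cdot\gamma\qquad\text{for every weight $j$ occurring in }R.
\end{equation}

\textit{Step 3: reduction modulo $p$.} Pull back $Z$ and $R$ to $Y\times Y$, and fix a point $z$ at which $R$ separates $s$-jets. Let $x\in Y\times Y$ be its image. We spread out all the above data over a finitely generated subring of $\C$. Then we pass to a geometric closed fiber, over a field $\kappa$ of arbitrarily large characteristic $p$, keeping the same notation. After shrinking the base, the varieties stay smooth and irreducible, $R$ still separates $s$-jets at $z$, and $T_Y|_C(P)$ stays ample. Intersection numbers are unchanged. Effective divisors stay non-negative on $\gamma$, because the divisors defining $\gamma$ stay ample.

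Put $t=\lceil np/s\rceil$, so that $t/p\to n/s$ as $p\to\infty$. Let $L=\Ol_Y(tB)$ and $\Ec=\Fr_*L$, where $\Fr$ is the absolute Frobenius. The bundle $\Ec$ has rank $p^d$. By \cite[Theorem 3.7]{Sun}, $\Fr^*\Ec$ has a filtration with quotients $L\otimes T^a$ for $0\le a\le d(p-1)$. Here $T^a\subseteq\Omega_Y^{\otimes a}$ is the truncated symmetric power, with a local basis indexed by the monomials of degree $a$ with all exponents $<p$. Taking first Chern classes gives
\begin{equation}\label{eq:c1}
c_1(\Ec)\equiv p^d\Big(\frac tpB+\frac{p-1}{2p}K_Y\Big).
\end{equation}

\textit{Step 4: for large $p$ we have $h^0(Y,\Ec\otimes\Ec)\le p^{2d}/2$.} By the projection formula,
$$h^0(\Ec\otimes\Ec)=h^0(L\otimes\Fr^*\Ec)\le\sum_ah^0(T^a\otimes L^2).$$
Filtering by the orders of vanishing along the flag, we get
$$h^0(Y,T^a\otimes L^2)\le\sum_{a_1,\dots,a_{d-1}\ge0}h^0(C,T^a|_C\otimes\Nc),\qquad\Nc=\Ol_C\Big(2tB-\sum_ia_i\ell_iM\Big).$$
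Tensor products of ample bundles are ample in characteristic $p$ \cite{Bar}, so $T_Y^{\otimes a}|_C(aP)$ is nef. Therefore a non-zero section of $\Omega_Y^{\otimes a}|_C\otimes\Nc$ vanishes at $P$ to order at most $\deg\Nc+a$. Moreover $a\le np\le ts\le t\mu$, so that
$$\deg\Nc+a\le\Big(3t-\sum_ia_i\ell_i\Big)\mu.$$
Hence a term of the sum vanishes unless $a_i\le3t/\ell_i$ for all $i$, and every term is at most $(3t\mu+1)\rk T^a$. Since the ranks add up to $p^d$,
$$h^0(\Ec\otimes\Ec)\le p^d(3t\mu+1)\prod_{i=1}^{d-1}\Big(\frac{3t}{\ell_i}+1\Big)=p^{2d}\Big(\Big(\frac{3n}s\Big)^d\vol(B)+o(1)\Big).$$
By (\ref{eq:vol}) and (\ref{eq:s}) we have $(3n/s)^d\vol(B)<(3/8)^d$, and the claim follows.

\textit{Step 5: a determinant.} The system $R^t$ separates $np$-jets at $z$. So it surjects onto
$$\Ol_{Z,z}/\mathfrak m_z^{[p]}=\big(\Ol_{Y\times Y,x}/\mathfrak m_x^{[p]}\big)\otimes\kappa[u]/(u^p-u(z)^p),$$
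where $\mathfrak m^{[p]}$ is the ideal generated by the $p$-th powers of the elements of $\mathfrak m$. This algebra is graded by the weight modulo $p$. Hence the elements of $R^t$ of weight divisible by $p$ span $\Ol_{Y\times Y,x}/\mathfrak m_x^{[p]}$. This quotient is the fiber at $x$ of $\Fr_*(L\boxtimes L)=\Ec\boxtimes\Ec$. By the projection formula, an element of weight $ip$ is a section of
$$(\Ec\boxtimes\Ec)\otimes\big(\Ol(iD)\boxtimes\Ol(-iD)\big).$$
Choose $p^{2d}$ such sections, of weights $i_\nu p$, that form a basis at $x$. Their determinant $\Theta$ is non-zero.

On the diagonal the twists are trivial, so all the chosen sections restrict to elements of $H^0(Y,\Ec\otimes\Ec)$. By Step 4, their values at any point of the diagonal span a space of dimension at most $p^{2d}/2$. So $\Theta$ has multiplicity at least $p^{2d}/2$ at every point of the diagonal.

For general $y$, the restriction of $\Theta$ to $Y\times\{y\}$ is thus a non-zero section with multiplicity $\ge p^{2d}/2$ at $y$. Its line bundle does not depend on $y$, and by (\ref{eq:c1}) it has class
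$$p^{2d}\Big(\frac tpB+\frac{p-1}{2p}K_Y\Big)+\sum_\nu i_\nu D.$$
By semicontinuity, this line bundle also has a non-zero section with multiplicity $\ge p^{2d}/2$ at $y_0$. We intersect the corresponding effective divisor on $\widehat Y$ with $\gamma$. Each $i_\nu p$ is a sum of $t$ weights of $R$, so $i_\nu D\cdot\gamma\le\frac tpB\cdot\gamma$ by (\ref{eq:j}). We obtain
$$\Big(\frac{2t}pB+\frac12K_Y-\frac12E\Big)\cdot\gamma\ge0.$$
For large $p$ we have $2t/p\le3n/s$, and this contradicts (\ref{eq:gamma}).
\end{proof}

\section{Irreducible Calabi--Yau varieties}

In this section we confront the two bounds, in order to prove:

\begin{teo}\label{teo:key}
Let $X$ be an irreducible Calabi--Yau variety, and $G$ a group of pseudo-automorphisms with no first integrals and no periodic divisors. Then $G$ fixes no non-zero rational pseudo-effective class.
\end{teo}

The hypotheses pass to subgroups of finite index. The one on periodic divisors can be arranged on any Calabi--Yau variety:

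\begin{lemma}\label{lemma:periodic}
Let $X$ be a Calabi--Yau variety and $G$ a group of pseudo-automorphisms without first integrals. Then $G$ has finitely many periodic divisors. They are exactly the divisors contracted by a birational contraction $X\dashrightarrow X'$ to a Calabi--Yau variety, on which $G$ acts by pseudo-automorphisms without periodic divisors.
\end{lemma}
\begin{proof}
Let $E$ be a reduced invariant divisor, and $\eta>0$ a rational number such that $(X,\eta E)$ is klt. Let $(X',\eta E')$ be given by Theorem \ref{teo:gmm}. The contraction is $E$-negative, so it contracts only components of $E$. We have $K_{X'}\sim_\Q0$, so $X'$ is crepant to $X$ and is a Calabi--Yau variety. Corollary \ref{cor:torsion} gives $E'\sim_\Q0$, that is, $E'=0$. So all the components of $E$ are contracted, and there are at most $\rho(X)$ of them. Now let $E$ be the union of all the periodic divisors. The prime divisors of $X'$ correspond to the non-periodic ones of $X$, and $G$ permutes them.
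\end{proof}

\begin{prop}\label{prop:primitive}
In the situation of Theorem \ref{teo:key}, the group $G$ is primitive.
\end{prop}
\begin{proof}
Suppose that there is an invariant fibration whose base and fibers have positive dimension. Represent it by a morphism $\pi:X_1\to Y$ of smooth projective varieties, smooth over an open set $Y^\circ$, with fibers of dimension $e$. Let $\T\subseteq R^e\pi_*\Q$ be the smallest subvariation of Hodge structures on $Y^\circ$ containing the bundle $\mathcal H^{e,0}$. It lies in the primitive cohomology, so the cup product polarizes it.

The variation $\T$, with its integral lattice and its polarization, is compatible with shrinking $Y^\circ$. It is also a birational invariant of the generic fiber. Indeed, for a birational morphism $\mu$ of smooth projective families, $\mu^*$ is an isomorphism on $\mathcal H^{e,0}$, preserves cup products, and satisfies $\mu_*\mu^*=1$. So $g^*\T\cong\T$ over a dense open subset of $Y$ for every $g\in G$, and the period map of $\T$ is $G$-invariant.

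By \cite[Theorem 1.1]{BBT}, a period map is the composition of a dominant algebraic morphism to a quasi-projective variety with a closed analytic immersion. As $G$ has no first integrals, the period map is constant. Hence $\mathcal H^{e,0}$ is flat and $\T$ has finite monodromy. Let $Y'\to Y^\circ$ be the finite \'etale cover given by the kernel of the monodromy.

Since $X$ is canonical and $K_X\sim0$, there is a non-zero holomorphic top form $\omega$ on $X_1$. Over $Y'$ write $\omega=\sum_i\alpha_i\wedge\beta_i$, where the $\alpha_i$ are a flat orthonormal basis of $\mathcal H^{e,0}$ and the $\beta_i$ are holomorphic top forms on $Y'$. By Fubini the $\beta_i$ are square integrable, so they extend to a smooth compactification of $Y'$. One of them is non-zero. Its pull-back to the normalization $X'$ of $X$ in $\C(X)\otimes_{\C(Y)}\C(Y')$ is a non-zero reflexive form of positive degree, whose kernel contains the tangent spaces of the fibers.

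Every $g\in G$ lifts to $X'$, because $g^*\T\cong\T$. So the branch divisor of $X'\to X$ is invariant, hence empty. Thus $X'$ is a quasi-\'etale cover, contradicting the irreducibility of $X$.
\end{proof}

\begin{lemma}\label{lemma:fg}
In the situation of Theorem \ref{teo:key}, some finitely generated subgroup of $G$ has no first integrals and no periodic divisors.
\end{lemma}
\begin{proof}
Choose a finitely generated $G_1<G$ such that $K_{G_1}$ has minimal transcendence degree. Then $K_{G_2}=K_{G_1}$ for every finitely generated $G_2$ with $G_1<G_2<G$, so $K_{G_1}$ is $G$-invariant. By Proposition \ref{prop:primitive} it is $\C$ or $\C(X)$. In the second case all finitely generated subgroups of $G$ are finite. The image of $G$ in $\mathrm{GL}(\Cl(X)/\mathrm{tors})$ is then a torsion group, hence finite. The kernel is finite by Lemma \ref{lemma:big}, so $G$ is finite, which is absurd. Thus $G_1$ has no first integrals.

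By Lemma \ref{lemma:periodic}, the $G_1$-periodic divisors form a finite set. Each of them is moved outside this set by some element of $G$, and we add these elements to $G_1$.
\end{proof}

We now assume that Theorem \ref{teo:key} fails, and we fix some notation for the rest of the section. By Lemma \ref{lemma:fg} we may take $G$ generated by a finite symmetric set $S\ni1$, and $G$ is primitive by Proposition \ref{prop:primitive}. By Lemma \ref{lemma:big} there is a pseudo-effective Cartier divisor $D\not\equiv0$ with $g^*D\sim D$ for all $g\in G$. It is not big, as $G$ is infinite.

Let $Z$ be the torsor of Section 4, with $d=\dim X$ and $n=2d+1$. For $g\in S$ choose $a_g\in\C(X)$ with $\dv(a_g)=g^*D-D$. Let $\Gamma<\Bir(Z)$ be generated by the maps sending $(x_1,x_2,u)$ to
\begin{equation}\label{eq:gens}
(gx_1,\,x_2,\,a_g(x_1)u),\qquad(x_1,\,gx_2,\,a_g(x_2)^{-1}u),\qquad(x_1,\,x_2,\,2u).
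\end{equation}
Let $\Sigma$ consist of these maps, their inverses and the identity. If $\tau\in\Gamma$ lies over $(g,g')\in G\times G$, then for every divisor $B$
\begin{equation}\label{eq:pull}
\tau^*\big(H^0(B+jD)\otimes H^0(B-jD)\,u^j\big)=H^0(g^*B+jD)\otimes H^0(g'^*B-jD)\,u^j.
\end{equation}

\begin{lemma}\label{lemma:orbits}
If a $\Gamma$-invariant fibration on $Z$ has fibers of positive dimension, then its general fibers are unions of $\Gm$-orbits.
\end{lemma}
\begin{proof}
Let $\Fc\ne0$ be the distribution tangent to the fibers. It is invariant under $u\mapsto2u$, hence under $\Gm$. Suppose that it does not contain $u\partial_u$. Then it projects isomorphically to a $G\times G$-invariant distribution $\Gc\neq 0$ on an open subset of $X\times X$. Write $T_{X\times X}=T_1\oplus T_2$.

Assume first that $\Gc\cap T_1\ne0$. Restrict the fibration to the slice of $Z$ over $X\times\{x_2\}$, for a general $x_2$. The functions constant on the components of its fibers form a subfield $K\subseteq\C(X)(u)$ of transcendence degree $\le d$, algebraically closed in $\C(X)(u)$. It is stable under $\Gm$ and under the first maps in (\ref{eq:gens}), and it is not contained in $\C(X)$.

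Take $r(u)\in K\setminus\C(X)$. The rational function $t\mapsto r(tu)$ takes values in $K$ at all $t\in\C^*$, so it belongs to $K(t)$ by interpolation. Write it in lowest terms. The ratios of the non-zero coefficients of its numerator and denominator lie in $K$, and one of them has the form $\psi=\varphi u^j$ with $\varphi\in\C(X)^*$ and $j\ne0$. As $\psi$ is transcendental over $\C(X)$, the $G$-invariant field $K\cap\C(X)$ has transcendence degree $<d$. By primitivity it is $\C$. So the first maps in (\ref{eq:gens}) multiply $\psi$ by constants, which means that the divisor $\dv(\varphi)+jD$ is $G$-invariant. There are no periodic divisors, so $jD\sim0$, a contradiction. The case $\Gc\cap T_2\ne0$ is symmetric.

Assume now that $\Gc\cap T_1=\Gc\cap T_2=0$, and fix a general $x_2$. For general $x_1$, the space $\Gc_{(x_1,x_2)}$ is the graph of an injective map from a non-zero subspace $U(x_1)\subseteq T_{x_2}X$ to $T_{x_1}X$. Invariance gives $U(gx_1)=U(x_1)$, so $U$ is constant, since $G$ has no first integrals. A non-zero vector of $U$ then defines a non-zero $G$-invariant rational vector field on $X$. Its polar divisor is invariant, hence empty. But $X$ has no vector fields.
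\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:key}]
Let $H$ be very ample. For a rational $\delta>0$ put $A=D+\delta H$, which is big, and $w=w(A)$. Fix a rational $c\ge1$ such that $cH-g^*H$ is big for all $g\in S^n$. Then
\begin{equation}\label{eq:compare}
cA-g^*A\sim_\Q(c-1)D+\delta(cH-g^*H)\quad\text{is big for all $g\in S^n$ and all }\delta.
\end{equation}
The positive constants $c_1,c_2$ below do not depend on $\delta$.

\textit{Step 1: the lower bound on $X$.} For some divisible $t$, the system $H^0(X,tA)$ contains a non-zero function of order $>tw/2$ at a very general point. As $G$ is primitive, the only invariant fibration with fibers of positive dimension is the constant map. Theorem \ref{teo:lower} gives $\eps\big(\sum_{g\in S^d}g^*A\big)\ge w/(2d)$. By (\ref{eq:compare}), there is $c_1$ such that
$$\eps(A)>\theta:=c_1w.$$
Since $D$ is not big, $\vol(A)\to0$ as $\delta\to0$. So $\theta\to0$ by (\ref{eq:vol}), and we may assume $0<\theta<1$.

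\textit{Step 2: a linear system with many weights.} Fix $\delta$, and let $m$ be large and divisible. Then $H^0(X,mA)$ separates $\lfloor m\theta\rfloor$-jets at a general point. Moreover $H^0(X,2mA+jD)\ne0$ for $|j|\le m$. To see this, fix positive integers $l,b$ such that $l\delta/2$ is an integer and both $l(D+\frac\delta2H)$ and $D+bH$ have sections. Write $2m+j=al+a'$ with $0\le a'<l$. Then
$$2mA+jD=al\Big(D+\frac\delta2H\Big)+a'(D+bH)+\Big(2m\delta-\frac{al\delta}2-a'b\Big)H,$$
and the last coefficient is an integer $\ge m\delta/2-lb\ge0$.

Choose an effective divisor $B\sim3mA$, and put
$$V=\bigoplus_{|j|\le m}H^0(X,B+jD)\otimes H^0(X,B-jD)\,u^j.$$
As $B\pm jD\sim mA+(2mA\pm jD)$, each of these $2m+1$ tensor products separates $\lfloor m\theta\rfloor$-jets at a general point of $X\times X$.

\textit{Step 3: the lower bound on $Z$.} Let $F$ be the fiber through a very general point of a $\Gamma$-invariant fibration, with $e=\dim F\ge1$. By Lemma \ref{lemma:orbits}, $F$ is the preimage of a subvariety of $X\times X$ of dimension $e-1$. So the restrictions to $F$ of the different weight spaces are independent, and
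$$\dim V|_F\ge(2m+1)\binom{\lfloor m\theta\rfloor+e-1}{e-1}\ge\frac{2m^e\theta^{e-1}}{e!}\ge\frac{2T^e}{e!},\qquad T:=m\theta^{1-1/n}.$$
The last inequality uses $\theta<1$ and $e\le n$. Vanishing to order $>T$ at a smooth point of $F$ imposes $\binom{\lfloor T\rfloor+e}{e}$ conditions. For large $m$ this is less than $2T^e/e!$ for all $e\le n$. So Theorem \ref{teo:lower} applies to $V$, $\Sigma$ and $T$.

Let $B'=\sum_{\tau\in\Sigma^n}(g_\tau^*B+g_\tau'^*B)$, where $\tau$ lies over $(g_\tau,g'_\tau)\in S^n\times S^n$. By (\ref{eq:pull}) and the effectivity of $B$, we have $\prod_{\tau\in\Sigma^n}\tau^*V\subseteq H^0(Z,B'_Z)$. Hence $\eps(B'_Z)\ge T/n$.

\textit{Step 4: conclusion.} By (\ref{eq:compare}) we have $w(B')\le 6cm|\Sigma^n|\,w=c_2m\theta$. Theorem \ref{teo:upper} now gives
$$\frac{m\theta^{1-1/n}}{n}\le\eps(B'_Z)\le8n\,c_2\,m\theta.$$
So $\theta\ge(8n^2c_2)^{-n}$ for all small $\delta$, contradicting $\theta\to0$.
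\end{proof}

\section{Non-uniruled varieties}

We now return to arbitrary non-uniruled varieties. First we make the decomposition of Theorem \ref{teo:bb} compatible with the group.

\begin{prop}\label{prop:split}
Let $X$ be a Calabi--Yau variety, and $G$ a group of pseudo-automorphisms with no first integrals and no periodic divisors. There is a generically finite morphism
$$\nu:\widetilde X=A\times X_1\times\dots\times X_r\longrightarrow X$$
contracting no divisor, with $A$ abelian and the $X_i$ irreducible Calabi--Yau varieties, and a group $\widetilde G$ of lifts surjecting onto a subgroup of finite index of $G$, such that:
\begin{enumerate}
\item $\widetilde G$ acts diagonally. On each factor it acts by pseudo-automorphisms, with no first integrals and no periodic divisors.
\item If $r=0$, then $\nu$ is Galois and $\widetilde G$ normalizes its Galois group.
\end{enumerate}
\end{prop}
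\begin{proof}
Take the cover of Theorem \ref{teo:bb}. If $r=0$, replace it by its Galois closure. This is \'etale over $A$ by purity, hence again an abelian variety. The smooth locus of $X$ has finitely generated fundamental group, so $X$ has finitely many quasi-\'etale covers of any given degree. Pseudo-automorphisms permute them. So a subgroup of finite index of $G$ lifts to $\widetilde X$. The lifts are pseudo-automorphisms without periodic divisors, and without first integrals by Lemma \ref{lemma:first}.

The lifts act on the finite-dimensional algebra $\End(T_{\widetilde X})$. The $X_i$ have no reflexive $1$-forms and no vector fields. So by K\"unneth there are no non-zero maps between the summands of $T_{\widetilde X}$ coming from different factors. The projections onto these summands are therefore central idempotents. There are finitely many central idempotents, so a subgroup $\widetilde G$ of finite index fixes all of them. The differentials of its elements preserve each summand, hence $\widetilde G$ acts diagonally. The other claims in (1) follow from those on $\widetilde X$. Finally we replace each $X_i$ by a small $\Q$-factorialization.
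\end{proof}

\begin{teo}\label{teo:transitive}
Let $X$ be a non-uniruled projective variety. If a group $G<\Bir(X)$ has zero entropy and no first integrals, then $X$ is birational to an abelian variety.
\end{teo}
\begin{proof}
By Corollary \ref{cor:model} and Lemma \ref{lemma:periodic} we may assume that Proposition \ref{prop:split} applies. The group $\widetilde G$ has zero entropy on every factor. If $r>0$, Lemma \ref{lemma:class} and Theorem \ref{teo:key} contradict each other on $X_1$. So $r=0$, and $X$ is the quotient of $A$ by a finite group normalized by $\widetilde G$. This group consists of translations by Lemma \ref{lemma:translations}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:groups}]
Let $G$ have zero entropy. The geometric generic fiber of $\pi_G$ is not uniruled. By Lemma \ref{lemma:first}, $G_0$ acts on it without first integrals, and with zero entropy. So $\pi_G$ is an abelian fibration by Theorem \ref{teo:transitive}. Both implications now follow from Lemma \ref{lemma:integrable}.
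\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
If some $\MW(\pi)$ has finite index, then $\Bir(X)$ is integrable and has zero entropy. Conversely, let $G=\Bir(X)$ have zero entropy. By the previous proof, the generic fiber of $\pi=\pi_G$ is birational to a torsor $T$ under an abelian variety $A$ over $K_G$. A subgroup of finite index of $G$ acts on $T$ with unipotent linear parts. It is enough to show that $\End(A)$ has no non-zero nilpotent element, since this subgroup then lies in $\MW(\pi)$.

Otherwise there is $0\ne\phi\in\End(A)$ with $\phi^2=0$. After replacing $\phi$ by a multiple, its image $\phi^\dagger$ under the Rosati involution of a polarization also lies in $\End(A)$. Choose a closed point of $T$, with geometric points $y_1,\dots,y_N$. The morphism $\varrho:T\to A$ given by $\varrho(y)=\sum_i(y-y_i)$ is defined over $K_G$ and has linear part $N$. So
$$y\longmapsto y+\phi(\varrho(y)),\qquad y\longmapsto y+\phi^\dagger(\varrho(y))$$
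are automorphisms of $T$, with linear parts $1+N\phi$ and $1+N\phi^\dagger$. By the positivity of the Rosati involution, their composition acts on $H_1$ with trace
$$2\dim A+N^2\tr(\phi\phi^\dagger)>2\dim A.$$
It therefore has spectral radius $>1$, and it defines an element of $\Bir(X)$ of positive entropy. This is a contradiction.
\end{proof}

The fibration found in this proof is canonical. For K3 surfaces, part (1) below is the uniqueness of the elliptic pencil with infinite automorphism group, on which the classification in \cite{Mez} is based.

\begin{cor}\label{cor:unique}
Let $X$ be a non-uniruled projective variety of zero entropy, and $\pi=\pi_{\Bir(X)}$.
\begin{enumerate}
\item $\MW(\pi)$ is Zariski dense in the abelian variety of $\pi$. The general fibers of any other abelian fibration with this property are contained in fibers of $\pi$.
\item If $q(X)=0$, then $\Bir(X)$ has a subgroup of finite index isomorphic to some $\Z^r$.
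\end{enumerate}
\end{cor}
\begin{proof}
By Lemma \ref{lemma:first}, $\MW(\pi)$ has no first integrals on the geometric generic fiber of $\pi$, so it is dense. If $\MW(\pi')$ is dense, the first integrals of $\Bir(X)$ are constant on the fibers of $\pi'$. This proves (1). If $q(X)=0$, no abelian variety acts non-trivially on a model of $X$ \cite{Mat}. So the $\C$-trace of $A$ is zero, and $\MW(\pi)$ is finitely generated by the Lang--N\'eron theorem.
\end{proof}

\begin{esempio}
Let $X$ be a Calabi--Yau threefold with $q(X)=0$ and $\Bir(X)$ infinite. Then either $X$ has a birational automorphism of positive entropy, or $\Bir(X)$ is, up to finite index, the Mordell--Weil group of a rational fibration in elliptic curves or in abelian surfaces. In particular, two distinct fibrations in abelian surfaces with dense Mordell--Weil groups force positive entropy. In this dimension Theorem \ref{teo:gmm} is classical.
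\end{esempio}

\begin{proof}[Proof of Theorem \ref{teo:integrals}]
The polar divisor of a first integral is invariant and moves in a pencil without fixed components. Conversely, let $D\not\equiv0$ be an invariant rational class in the closed movable cone, and suppose that $G$ has no first integrals. Let $X\dashrightarrow X'$ be the contraction of Lemma \ref{lemma:periodic}, and $D'$ the push-forward of $D$.

We check that $D'\not\equiv0$. Otherwise $D+E_-\equiv E_+$, with $E_\pm$ effective, contracted, and without common components. We use Nakayama's asymptotic multiplicities $\sigma_P$ \cite[Chapter III]{Nak}. They are subadditive and vanish on the closed movable cone. As $E_+$ is exceptional over $X'$, we have $\sigma_P(E_+)=\mult_P(E_+)$. For a component $P$ of $E_+$ this would give $0<\sigma_P(E_+)\le\sigma_P(D)+\sigma_P(E_-)=0$. So $E_+=0$, and $D\equiv-E_-$ is zero since it is pseudo-effective, a contradiction.

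Apply Proposition \ref{prop:split} to $X'$. Since $q(X_i)=0$, we have $\Pic(\widetilde X)=\Pic(A)\times\prod_i\Pic(X_i)$. Taking $D'$ Cartier, write $\nu^*D'\sim D_A+\sum_iD_i$. Restricting to very general slices shows that each summand is pseudo-effective and numerically invariant. By Theorem \ref{teo:key} all the $D_i$ are numerically trivial, hence torsion.

So $D_A\not\equiv0$. A pseudo-effective rational class on an abelian variety is numerically semiample. Pushing forward to $X'$, we see that a multiple of $D'$ is numerically equivalent to an effective divisor through any general point. As $q(X')=0$, after replacing $D'$ by a multiple we have $h^0(D')\ge2$, all $D_i\sim0$, and $g^*D'\sim D'$ for all $g\in G$.

Then $h^0(A,D_A)\ge2$, so $\Ol(D_A)$ is the pull-back of an ample line bundle on a non-zero quotient $A'$ of $A$ by an abelian subvariety. The group $\widetilde G$ acts on $A'$ preserving this line bundle, hence through a finite group. So it has a first integral, a contradiction.
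\end{proof}

\section{Varieties with a finite invariant volume}

In this last section $X$ may be uniruled. A volume of finite mass becomes a holomorphic form on a cyclic cover, which brings us back to the previous section.

\begin{proof}[Proof of Theorem \ref{teo:volume}]
Let $G$ have zero entropy. We may assume that $G$ itself preserves $|\omega|^{2/m}$, of finite mass. Then $g^*\omega/\omega$ has modulus $1$, hence it is constant for all $g\in G$. Write $\omega=\varphi\eta^m$, with $\eta$ a rational top form, and let $\widehat X$ be a smooth projective model of $\C(X)(\varphi^{1/m})$. The top form $\varphi^{1/m}\eta$ is square integrable on $\widehat X$, hence holomorphic. So $\widehat X$ is not uniruled.

Since $g^*\varphi/\varphi$ is an $m$-th power, every $g\in G$ lifts to $\widehat X$. The group $\widehat G$ of all the lifts has zero entropy. By Lemma \ref{lemma:first} and Theorem \ref{teo:transitive}, the geometric generic fiber of $\pi_{\widehat G}$ is birational to an abelian variety $A$, on which $\widehat G_0$ has no first integrals. As $K_{\widehat G}$ is algebraic over $K_G$, the geometric generic fiber of $\pi_G$ is birational to $A/\Phi$, where $\Phi$ is the subgroup of $\mathrm{Gal}(\widehat X/X)$ fixing $K_{\widehat G}$. The group $\widehat G_0$ normalizes $\Phi$, so $\Phi$ consists of translations by Lemma \ref{lemma:translations}. Hence $\pi_G$ is an abelian fibration, and $G$ is integrable by Lemma \ref{lemma:integrable}.

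Conversely, let $G$ be integrable, so that it has zero entropy. Represent the abelian fibration by a morphism $\pi:X\to Y$ of smooth projective varieties. Let $\eta$ be the product of a non-zero holomorphic top form of the generic fiber with a non-zero rational top form on $Y$. Fiberwise affine maps with unipotent linear part preserve $\eta$. If $Y$ is a point, we are done.

Otherwise, the poles of $\eta$ do not dominate $Y$. So they are bounded by $\pi^*B$ for some very ample effective divisor $B$. Take a general $B'\in|2B|$ and $\varphi\in\C(Y)$ with $\dv(\varphi)=2B-B'$. The form $\omega=\varphi\eta^2$ is preserved by the same maps. It has at most simple poles, along the divisor $\pi^*B'$, which is smooth by Bertini. Since $1/|z|$ is locally integrable on $\C$, the volume $|\omega|$ has finite mass.
\end{proof}

\begin{esempio}
The finiteness of the mass cannot be dropped. The map $g(x,y)=(2x,xy)$ of $\Prj^2$ preserves $dx\wedge dy/xy$. Its iterates are $g^n(x,y)=(2^nx,\,2^{n(n-1)/2}x^ny)$, so it has zero entropy. The orbit of $(1,1)$ is Zariski dense, since distinct monomials have different orders of growth along it. So $g$ has no first integrals. As $\Prj^2$ is not birational to an abelian surface, $\langle g\rangle$ is not integrable.
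\end{esempio}

\end{document}
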